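# Heights of modular curves of arbitrary level

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove asymptotic formulas for the stable Faltings height, the stable and admissible self-intersections of the dualizing sheaf, and the Gross–Schoen height of $X_\Gamma$, uniformly over all congruence subgroups $\Gamma\subset \mathrm{SL}_2(\mathbb Z)$. We deduce a Bogomolov theorem with optimal constants, and that only finitely many of these curves have torsion Ceresa cycle. Instead of computing stable models, we show that the Hodge–Tate period map determines their metrics up to a negligible error.

## 1. Introduction

Let $\Gamma\ni-1$ be a congruence subgroup of index $d$ and exact level $N=\prod p^{n_p}$. Suppose $X=X_\Gamma$ has genus $g\ge2$. We study four invariants, each normalized to be independent of the number field:

- $\omega^2$, the Arakelov self-intersection of the dualizing sheaf of a semistable model;
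- $\omega_a^2$, Zhang's admissible self-intersection [Z1];
- $h_F$, the stable Faltings height of the Jacobian;
- $h_{GS}$, the height of the Gross–Schoen cycle based at $\xi=K_X/(2g-2)$ [Z2].

### Previous results

To my knowledge, stable asymptotics were known for three families.

- For $X_0(N)$ with $N$ squarefree and prime to $6$: $\omega^2\sim3g\log N$ (Abbes–Ullmo [AU], Michel–Ullmo [MU]) and $h_F\sim\frac13g\log N$ (Jorgenson–Kramer [JK]).
- For $X_1(N)$ with suitable squarefree $N$: $\omega^2\sim 3g\log N$, with a corresponding formula for $h_F$ (Mayer [Ma]).
- For $X_0(p^2)$: $\omega^2\sim2g\log p^2$ and $h_F\sim\frac16g\log p^2$ (Banerjee–Chaudhuri [BC]).

Dolce–Mercuri [DM] and Grados–von Pippich [GP] treat regular models that are in general not semistable. Javanpeykar [Ja] gives upper bounds polynomial in $d$ for every $\Gamma$. Kramer conjectured that $\omega^2\sim3g\log N$ for arbitrary modular curves (see [GP, §1.1]). The known asymptotics all rely on explicit special fibres, which become very complicated in deep level [W].

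### The main theorem

Let $H$ be the closure of $\Gamma$ in $\mathrm{SL}_2(\hat{\mathbb Z})$, and put $H_p=H\cap\mathrm{SL}_2(\mathbb Z_p)$. For $p\mid N$ define a pro-$p$ group $P$ as follows. If $p\ge5$, it is the unique Sylow pro-$p$ subgroup of $H_p$. If $p\le3$, it is $\{\gamma\in H_p:\gamma\equiv1 \bmod p^2\}$.

Let $\Lambda$ be the $\mathbb Z_p$-span of $\log P$. Let $a_1\le a_2\le a_3$ be the valuations of the elementary divisors of the form $\operatorname{tr}(xy)$ on $\Lambda$. Call $p$ *exceptional* if $p\ge5$ and $(a_1,a_2,a_3)=(k,k+1,2k+1)$ for some $k$. Put
$$c_p=\begin{cases}a_2+a_3+\frac12&\text{if $p$ is exceptional,}\\ a_2+a_3&\text{otherwise.}\end{cases}$$
If $p\ge5$ and $P$ is the pro-$p$ radical of an Iwahori subgroup $I$, put $t_p=[I:H_p]^{-2}$. Otherwise put $t_p=0$.

**Theorem A.** *The following hold up to errors $O(\log\log N)$ with absolute implied constants:*
$$\frac{\omega^2}{g}=\sum_{p\mid N}c_p\log p,\qquad \frac{12h_F}{g}=\sum_{p\mid N}(c_p+t_p)\log p,$$
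$$\frac{\omega_a^2}{g}=\sum_{p\mid N}\Big(c_p-\frac{t_p}3\Big)\log p,\qquad \frac{h_{GS}}{g}=\sum_{p\mid N}\Big(c_p-\frac{t_p}2\Big)\log p.$$

Write $N_1=\prod_{p\parallel N}p$. For every $N$ we obtain, up to $O(\log\log N)$:

| Curve | $\omega^2/g$ | $h_F/g$ |
|---|---|---|
| $X_0(N)$ | $2\log N+\log N_1$ | $\frac16(\log N+\log N_1)$ |
| $X_1(N)$ | $3\log N$ | $\frac14\log N$ |
| $X(N)$, Cartan and normalizer-of-Cartan curves | $4\log N$ | $\frac13\log N$ |

This recovers the three known cases. It also gives the correct form of Kramer's conjecture.

**Corollary 1.** *The set of limit points of $\omega^2/(g\log N)$ as $N\to\infty$ is exactly $[2,4]$.*

Let $e(X)$ be the essential minimum of the Néron–Tate height $\hat h(x)=-\langle x-\xi,x-\xi\rangle$ on $X(\bar{\mathbb Q})$.

**Corollary 2.** *For every $\Gamma$,*
$$\tfrac12\log N-O(\log\log N)\le e(X)\le\log N+O(\log\log N).$$
*Up to the error term, the upper bound is an equality for $X(N)$ and the Cartan curves. The lower bound is an equality for $X_0(N)$ when $N$ is a square.*

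For $X_0(p^2)$ this closes the gap of a factor $2$ in [BC, Theorem 1.1].

**Corollary 3.** *For all but finitely many $\Gamma$, the Gross–Schoen and Ceresa cycles of $X_\Gamma$ have infinite order modulo rational equivalence.*

This proves the finiteness conjectured by Qiu [Q] in the case of congruence subgroups of $\mathrm{SL}_2(\mathbb Z)$. It was known for particular families, including $X_0(N)$ [KLQY, LR].

*A discrepancy.* The paper [GP] states $2g\log N$ for a regular model of $X(N)$, with $N$ odd, composite and squarefree. Passing to the stable model cannot increase the normalized self-intersection, so this conflicts with the table. I believe the constant there should be $4$: the scattering function at $(0,\infty)$ carries a factor $N^{-2s}$ for $X(N)$, against $N^{-s}$ for $X_0(N)$. Nothing below uses [GP].

### Method

The stable model metric is a $p$-adic Kobayashi metric, a notion going back to Cherry [Ch]. We compute it from the geometric Sen operator, whose relation to Kodaira–Spencer is due to Faltings and Pan [Pa]. The main new ingredients are an integral Schwarz lemma for this operator and its converse (§§3–4), and a bound on the diameter of the reduction graph that is uniform in the level (§6).

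All implied constants are absolute. Galois conjugates of $X$ correspond to $\mathrm{GL}_2(\hat{\mathbb Z})$-conjugates of $H$, so our estimates hold at every place. We average over the places above each prime without further comment.

## 2. Preliminaries

### Cusps and elliptic points

**Lemma 2.1.** *We have $N\le d$, and $X$ has $O(d^{49/50})$ cusps and elliptic points. Hence $g=d/12+O(d^{49/50})$.*

*Proof.* The level is a cusp width [La], so $N\le d$.

An irreducible representation of $\mathrm{SL}_2(\hat{\mathbb Z})$ of exact level $m$ has dimension $\gg m^{1-\epsilon}$. The centralizer of $\gamma=\left(\begin{smallmatrix}1&w\\0&1\end{smallmatrix}\right)$ modulo $m$ has order $\ll w^3m^{1+\epsilon}$. So the normalized character at $\gamma$ is $\ll w^{3/2}m^{-1/2+\epsilon}$.

Decompose the permutation representation on $\mathrm{SL}_2(\mathbb Z)/\Gamma$. The constituents of level at most $d^{1/5}$ have total dimension at most $d^{4/5}$. Hence $\gamma$ has $O(w^{3/2}d^{0.91})$ fixed points. The same bound with $w=1$ holds for elliptic elements. Sum over $w\le d^{1/50}$, and note that at most $d^{49/50}$ cusps are wider than this. ∎

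### Discs

Fix $p$. Let $C=\mathbb C_p$, with ring of integers $O$ and valuation $v(p)=1$. Fix $\varpi\in O$ with $v(\varpi)=2/(p-1)$. Let $\mathbb D$ be the closed unit disc. A subdisc of relative radius $p^{-r}$ has *depth* $r$. For a lattice $U$ write $U_O=U\otimes O$.

Let $Y$ be a hyperbolic curve over $C$. The complement of the skeleton of its stable pointed model is a disjoint union of open discs, the *maximal discs*. That model defines the *stable metric* on the log canonical bundle. If $t$ identifies a maximal disc with the open unit disc, then $dt$ has norm $1$.

**Lemma 2.2.** *Every map $\phi:\mathbb D\to Y$ lands in a maximal disc, so $\|\phi'(0)\|\le1$. Every tangent vector of norm $<1$ is $\phi'(0)$ for some $\phi$, which can be taken to be an open immersion if the vector is nonzero.*

*Proof.* Suppose the preimage of the skeleton is nonempty, and take a minimal point of it. The downward directions there form an affine line. It maps nonconstantly to a residue curve with its skeleton directions removed. That curve is $\mathbb G_m$ or hyperbolic, a contradiction. The last assertion is clear. ∎

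We use three facts about finite étale Galois covers of $\mathbb D$.

- **(D1)** Covers of degree prime to $p$ split.
- **(D2)** Covers of degree $p$ split over every subdisc of depth $3$.
- **(D3)** If the monodromy group is a $p$-group, it equals the decomposition group at the Gauss point.

The first is standard, and the second is Kummer theory. For the third, a cover split at the Gauss point glues with a trivial cover to give an étale cover of $\mathbb P^1$, so it splits. Thus the decomposition group generates the monodromy group normally, which in a $p$-group forces equality.

Let $M=3$, or $M=4$ if $p=3$. Put $X'=X_{\Gamma\cap\Gamma(M)}$, and let $Y'$ be the complement of its cusps. The map $X'\to X$ is Galois of degree dividing $24$. Prime-to-$p$ torsion is constant on each non-cuspidal residue disc of $X(M)$. So a disc inside such a residue disc lifts to $Y'$, through a given point, exactly when its $p$-adic monodromy lies in $H_p$.

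### Groups and lattices

Let $p\mid N$, and first let $p\ge5$. By Serre's lemma, a closed subgroup of $\mathrm{SL}_2(\mathbb Z_p)$ that surjects onto $\mathrm{SL}_2(\mathbb F_p)$ is the whole group. So the image of $H_p$ modulo $p$ has order prime to $p$ or lies in a Borel subgroup, and $P$ is indeed unique. By [GK, Theorems A and B], $\Lambda$ is a Lie lattice and $P=\exp\Lambda$.

Choose an orthogonal basis $e_1,e_2,e_3$ of $\Lambda$. The $e_i$ anticommute, and $e_i^2$ is a scalar of valuation $a_i\ge1$. Since $2e_1e_2\in\Lambda$,
$$a_3\le a_1+a_2. \tag{2.1}$$
In a suitable basis of $C^2$ of determinant $1$, the $e_i/\sqrt{e_i^2}$ are the Pauli matrices, with $e_3$ diagonal. In this basis write a nilpotent matrix as
$$\theta=\begin{pmatrix}-xy&x^2\\-y^2&xy\end{pmatrix}. \tag{2.2}$$
Its Pauli coordinates $y_i$ satisfy $\sum y_i^2=0$. So the conditions $v(y_i)\ge a_i/2$ force $v(y_1)\ge a_2/2$, and
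$$\theta\in\Lambda_O\iff v(x^2),v(y^2)\ge a_2/2\ \text{ and }\ v(xy)\ge a_3/2. \tag{2.3}$$

Now let $p\le3$. For $\gamma=\exp z\in P$, the operator $\operatorname{Ad}\gamma-\operatorname{Ad}\gamma^{-1}$ is a unit times $2\operatorname{ad}z$. So $2[\Lambda,\Lambda]\subset\Lambda$. Hence $\exp(p^3\Lambda)$ is a uniform group. It is generated by powers of elements of $P$, so it lies in $P$. Choose the $e_i$ as an orthogonal basis of a sublattice of bounded index in $p^3\Lambda$. Then (2.1) and (2.3) hold up to bounded errors in the valuations.

By a *chain* we mean lattices $T_i\supset T_{i+1}$ in $\mathbb Q_p^2$ with $T_{i+2}=pT_i$, such that either all steps have index $p$, or $T_1=T_2$. Put $\mathfrak A_j=\{z:zT_i\subset T_{i+j}\text{ for all }i\}$. Evaluation on a suitable basis $b_1,b_2$ of $T_0$ identifies $\mathfrak A_j$ with $T_j\oplus T_{j+1}$ in the first case and with $T_j\oplus T_j$ in the second.

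**Lemma 2.3.** *There are a chain, an integer $k\ge1$ and a lattice $\mathcal A$ with $\mathfrak A_{2k}\subset\mathcal A\subset\mathfrak A_k$ such that:*

1. *$(1+\mathcal A)\cap\mathrm{SL}_2\subset P$;*
2. *$\mathcal A_O$ contains all nilpotent elements of $\Lambda_O$ (of $p^{O(1)}\Lambda_O$ if $p\le3$);*
3. *$\mathfrak A_{2k-1}\subset\mathcal A$ unless $p$ is exceptional.*

*Proof.* Let $p\ge5$, and let $\mathfrak M=M_2(O)$ in the basis used for (2.2). The order $\mathfrak M\cap M_2(\mathbb Q_p)$ is spanned by $1$ and multiples of the $e_i$. It has reduced discriminant $1$ or $p$, so it is the order of a chain. For this chain,
$$\mathfrak A_j=p^{j/2}\mathfrak M\cap M_2(\mathbb Q_p),\qquad p^{(j+1)/2}\mathfrak M\subset\mathfrak A_{j,O}. \tag{2.4}$$
Choose $k\in\{a_2-1,a_2\}$ with $k\equiv a_1 \bmod 2$, and put
$$\Lambda'=\langle p^{(k-a_1)/2}e_1,e_2,e_3\rangle,\qquad \mathcal A=\Lambda'\oplus p^k\mathbb Z_p.$$
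By (2.1), $a_3\le2k+1$, with equality only if $p$ is exceptional. This gives all the inclusions. The proof of (2.3) gives (2). For (1), the trace-free part of $\gamma$ is $\sinh\log\gamma$, which is a unit times $\log\gamma$.

Let $p\le3$, and form $\Lambda'$ in the same way. After rescaling, $e_1$ and $e_2$ generate an order of bounded discriminant, hence of bounded index in a maximal order $\mathfrak A$. With $m=\lfloor a_2/2\rfloor$,
$$p^{2m+O(1)}(\mathfrak A\cap\mathfrak{sl}_2)\subset\Lambda'\subset p^{m-O(1)}\mathfrak A.$$
After multiplying $\Lambda'$ by a bounded power of $p$, we get $p^{k-1}(\mathfrak A\cap\mathfrak{sl}_2)\subset\Lambda'\subset p^{k/2}\mathfrak A$ for some even $k\ge4$. Take $\mathcal A=\Lambda'+p^k\mathfrak A$. ∎

## 3. A Schwarz lemma and its converse

For a $p$-divisible group $G$ over $O$, let $D(G)$ be the Lie algebra of its universal vector extension. It sits in the Hodge sequence
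$$0\to F(G)\to D(G)\xrightarrow{\ \ell\ }\operatorname{Lie}(G)\to0.$$
Fix a generator of $\mathbb Z_p(1)$. The Hodge–Tate maps
$$\operatorname{Lie}(G)\xrightarrow{\ \iota\ }T_pG\otimes O\xrightarrow{\ \alpha\ }F(G)$$
form a short exact sequence after inverting $p$. The map $\iota$ is dual to $\alpha$ for $G^\vee$. By Fargues' theorem (see [Fa; PS, §1]), $\varpi$ kills the cokernel of $\alpha$.

Let $E/O$ be an elliptic curve, and identify $V=V_pE$ with $\mathbb Q_p^2$. A lattice $U$ in $V^r\oplus\mathbb Q_p^s$ is the Tate module of a group isogenous to $E[p^\infty]^r\times(\mathbb Q_p/\mathbb Z_p)^s$. Write $D(U)$, $F(U)$, $\operatorname{Lie}(U)$ for its modules, viewed as lattices in fixed $C$-vector spaces. Then
$$\varpi F(U)\subset\alpha(U_O)\subset F(U),\qquad \varpi\,\iota^{-1}(U_O)\subset\operatorname{Lie}(U)\subset\iota^{-1}(U_O). \tag{3.1}$$

A first-order deformation $\partial$ has a Kodaira–Spencer map $\kappa:F\to\operatorname{Lie}$. Define
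$$\theta(\partial)=\iota\circ\kappa\circ\alpha.$$
This operator is nilpotent and compatible with isogenies.

We identify $M_2(\mathbb Q_p)$ with $V^2$, so that monodromy acts by left multiplication. To a lattice $\mathcal A\subset M_2(\mathbb Q_p)$ we attach the lattice
$$\mathcal A^+=\mathcal A\oplus\mathbb Z_p\cdot(1,1)\subset V^2\oplus\mathbb Q_p.$$
An element $\gamma$ preserves $\mathcal A^+$ exactly when $\gamma\mathcal A=\mathcal A$ and $\gamma\in1+\mathcal A$. Put $R=O\langle t\rangle$.

**Proposition 3.1.** *If the monodromy of an elliptic curve over $R$ preserves $\mathcal A^+$, then $\theta(\partial_t)\in\mathcal A_O$ at every point of $\mathbb D(C)$.*

*Proof.* Let $\mathcal O$ be the complete valuation ring at the Gauss point. Schematic closures of finite subgroups are flat over $\mathcal O$. Hence $\mathcal A^+$ is the Tate module of a $p$-divisible group over $\mathcal O$.

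The derivation $\partial_t$ preserves $\mathcal O$. So $\alpha$, $\kappa$ and $\iota$ are all integral for this group, over the valuation ring $\bar{\mathcal O}$ of a completed algebraic closure. By functoriality their composite sends $(1,1)$ to $(\theta,0)$. Thus $\theta\in\mathcal A\otimes\bar{\mathcal O}$.

Modulo $p^n$, the operator $\theta$ is given by a matrix of power-bounded functions on the connected finite cover of $\mathbb D$ that trivializes the $p^n$-torsion. For large $n$, the coordinates of this matrix in a basis of $\mathcal A$ are bounded by $1$ above the Gauss point. By the maximum principle they are bounded by $1$ everywhere. ∎

For the converse, let $E_0$ be the curve isogenous to $E$ with Tate module $T_0$. Let $\eta:D(T_0)\to\varpi\operatorname{Lie}(T_0)$ be linear. The ideal $\varpi R$ has topologically nilpotent divided powers. By the theorems of Grothendieck–Messing and Serre–Tate [Me], the filtration $F_t=\ker(\ell-t\eta)$ defines a deformation $\mathcal E_\eta$ of $E_0$ over $R$. Its Kodaira–Spencer map at $0$ is $\eta|_F$, up to sign.

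**Proposition 3.2.** *Suppose an $O$-lattice $D'\subset D(\mathcal A)$ satisfies*
$$\eta\big(D'+F(\mathcal A)+O\alpha(1)\big)\subset\varpi\,\ell(D'). \tag{3.2}$$
*Then the monodromy of $\mathcal E_\eta$ lies in $1+\mathcal A$. Moreover, the Hodge–Tate maps of its fibres satisfy $\alpha_t(1)-\alpha_0(1)\in D(\mathcal A)$.*

*Proof.* The group attached to $\mathcal A^+$ is an extension of $\mathbb Q_p/\mathbb Z_p$ by the group attached to $\mathcal A$. So $D(\mathcal A^+)$ and $F(\mathcal A^+)$ are obtained from $D(\mathcal A)$ and $F(\mathcal A)$ by adjoining $(\alpha(1),1)$.

By (3.2) and completeness, $\ell-t\eta:D'\otimes R\to\ell(D')\otimes R$ is surjective. For each $\beta$ in a basis of $F(\mathcal A^+)$ we can therefore solve
$$(\ell-t\eta)\delta=t\eta\beta,\qquad \delta\in\varpi t\,D'\otimes R.$$
The vectors $\beta+\delta$ span a direct summand of $D(\mathcal A^+)\otimes R$ that lifts the Hodge filtration modulo $\varpi$. After inverting $p$ it equals $\ker(\ell-t\eta)$.

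By Grothendieck–Messing, the group attached to $\mathcal A^+$ deforms over $R$, together with its quasi-isogeny to $\mathcal E_\eta[p^\infty]^2\times\mathbb Q_p/\mathbb Z_p$. So the monodromy preserves $\mathcal A^+$, and $(\alpha_t(1),1)\in D(\mathcal A^+)$ for all $t$. ∎

If $\eta D(T_0)=\beta\operatorname{Lie}(T_0)$ with $\beta\in\varpi O$, then $\mathcal E_\eta$ parametrizes the disc of all deformations congruent to $E_0$ modulo $\beta$. Taking $\mathcal A=p^n\operatorname{End}(T_0)$ and $D'=D(\mathcal A)$ recovers a familiar fact.

- **(D4)** The $p^n$-torsion is constant on every disc of depth at least $n+v(\varpi)$ in a non-cuspidal residue disc of $X(M)$.

## 4. The stable metric

Let $p\mid N$. Put $b=a_3$ and $a=c_p-a_3$. In the coordinates (2.2) define
$$\|\theta\|_*=\max\big(p^{a/2}|x|^2,\ p^{a/2}|y|^2,\ p^{b/2}|xy|\big).$$
Let $\|\cdot\|_1$ be the stable metric of $Y'$.

**Theorem B.** *Let $\partial$ be a tangent vector at a point of $Y'(C)$ whose elliptic curve has good reduction. Trivialize the Tate module compatibly with the level structure. Then*
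$$\|\partial\|_1=p^{O(1/p)}\,\|\theta(\partial)\|_*.$$

### Upper bound

Suppose $\|\theta\|_*\le|\varpi|^c$, where $c$ is a large absolute constant. We construct a disc in $Y'$ with derivative $\pm\partial$. Then $\|\partial\|_1\le1$ by Lemma 2.2.

Take the chain and the lattice $\mathcal A$ from Lemma 2.3, so that $\theta\in\varpi^4\mathcal A_O$. Write $D_i,F_i,\operatorname{Lie}_i$ for the modules of $T_i$. By (3.1),
$$\kappa F_i\subset\varpi^2\operatorname{Lie}_{i+k},\qquad \kappa\alpha(1)\in\varpi\operatorname{Lie}(\mathcal A).$$
Use a splitting of $D_0$ to extend $\kappa$ to a map $\eta$ with $\eta D_0=\kappa F_0$. Since $D_1\subset D_0$, periodicity gives $\eta D_i\subset\varpi^2\operatorname{Lie}_{i+k-1}$ for all $i$. Hence
$$\kappa F(\mathcal A)\subset\varpi^2\operatorname{Lie}(\mathfrak A_{2k}),\qquad \eta D(\mathfrak A_j)\subset\varpi^2\operatorname{Lie}(\mathfrak A_{j+k-1}). \tag{4.1}$$

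It suffices to verify (3.2). For then the monodromy of $\mathcal E_\eta$ lies in $P$, and the isogenous family through $E$ defines the required disc.

If $p$ is not exceptional, then $\mathfrak A_{2k-1}\subset\mathcal A$, and $D'=D(\mathcal A)$ works.

Let $p$ be exceptional. By symmetry assume $|y|\le|x|$. We have $\theta\in\varpi^4p^{k/2+3/4}\mathfrak M$ and $xy\in\varpi^4p^{k+1/2}O$.

*Case $|x|=|y|$.* By (2.4), $\theta\in\varpi^4\mathfrak A_{2k,O}\subset\varpi^4\mathfrak A_{k+1,O}$. So the second inclusion in (4.1) holds with $k+1$ in place of $k$, and again $D'=D(\mathcal A)$ works.

*Case $|y|<|x|$.* Write $T_0=\langle b_1,b_2\rangle$ and $T_1=\langle pb_1,b_2\rangle$. Then $\mathfrak M$ is the endomorphism ring of $\langle b_1,p^{-1/2}b_2\rangle_O$. In this basis $e_3/\sqrt{e_3^2}$ is antidiagonal modulo the maximal ideal. The Hodge–Tate line is congruent to one of its eigenlines, so it is spanned by
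$$b_1+w\,p^{-1/2}b_2\qquad\text{with }|w|=1. \tag{4.2}$$
Its intersections with successive $T_{i,O}$ therefore differ by the factor $p^{1/2}$. By (3.1),
$$v(\operatorname{Lie}_{i+1}:\operatorname{Lie}_i)\in\big[\tfrac12-v(\varpi),\ \tfrac12+v(\varpi)\big], \tag{4.3}$$
where the left side is the valuation of the ratio of generators.

Take $D'=p^{1/4}D(\mathcal A)+D(\mathfrak A_{2k})$. Since $\theta\in\varpi^4p^{1/4}\mathfrak A_{k,O}$, the inclusions (4.1) improve by a factor $p^{1/4}$. With (4.3) this gives
$$\eta\big(D'+F(\mathcal A)\big)\subset\varpi\operatorname{Lie}(\mathfrak A_{2k}).$$
Finally,
$$\theta=\begin{pmatrix}xy&x^2\\y^2&xy\end{pmatrix}-2\begin{pmatrix}xy&0\\y^2&0\end{pmatrix}\in\varpi^4p^{1/4}\mathcal A_O+\varpi^4\mathfrak A_{2k,O}.$$
Both summands have their columns in the Hodge–Tate line. So $\kappa\alpha(1)\in\varpi\,\ell(D')$ by (3.1). This proves (3.2).

### Lower bound

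Suppose $0<\|\partial\|_1<1$. Then $\partial=\phi'(0)$ for an open immersion $\phi:\mathbb D\to Y'$, whose monodromy lies in $H_p$. For $p\ge5$ it lies in $P$, by (D1). For $p\le3$ it lies in $P$ after shrinking the disc by a bounded amount, by (D4).

Apply Proposition 3.1 to the span of $P-1$ and take trace-free parts. This gives $\theta\in\Lambda_O$. By (2.3) we are done unless $p$ is exceptional and larger than any prescribed absolute constant.

Assume this is the case, and replace $\partial$ by $\varpi^c\partial$. Assume $|y|\le|x|$ and put $s=v(x^2)$, so that $s\ge(k+1)/2+c\,v(\varpi)$. We must prove
$$s\ge k/2+3/4-O(1/p).$$
We may assume $s<k/2+3/4$. Then $v(xy)\ge k+\frac12>s$, so (4.2) and (4.3) apply. The idea is to show that the Hodge–Tate line moves along the disc.

*Step 1: a linear family inside the disc.* Construct $\mathcal E_\eta$ as in the upper bound, but with $\mathcal A=\mathfrak A_k$ and $D'=D(\mathfrak A_k)$. The map $\phi$ induces an étale map to the deformation disc of $E_0$. Since its derivative has no zero, its linear term dominates on $|t|\le|\varpi|$, where it is thus an isomorphism onto a disc. That disc contains the family $\mathcal E_\eta$. So $\mathcal E_\eta$ has monodromy in $P$, and $\theta_t\in\Lambda_O$ for $t=0,1$.

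*Step 2: the Hodge filtration moves.* An isogeny of degree $p$ has elementary divisors $(1,p)$ on $D$. Choose a basis with $D_0=\langle f_1,f_2\rangle$ and $D_1=\langle pf_1,f_2\rangle$. Write $F_t=\langle u_tf_1+f_2\rangle$. By (4.3), $v(u_0)=\frac12+O(1/p)$.

By (4.2), the matrix of $\theta$ in the basis $b_1,b_2$ has valuation $s-\frac12$. By (3.1), this is the valuation of $\kappa$ for $E_0$, up to $O(1/p)$. Hence
$$v(u_1/u_0-1)=s-1+O(1/p). \tag{4.4}$$

*Step 3: the Hodge–Tate line follows it.* Write $\alpha_t(b_i)=A_i(t)(u_tf_1+f_2)$. Then $w=-p^{1/2}A_1/A_2$. At $t=0$, the valuations of $A_1$ and $A_2$ are $0$ and $\frac12$, up to $O(1/p)$.

By Proposition 3.2, $\alpha_t(b_1)$ is constant modulo $D_k$, and $\alpha_t(b_2)$ is constant modulo $D_{k+1}$. Explicitly:

- if $k$ is odd, $A_1u$ and $A_2$ are constant modulo $p^{(k+1)/2}$;
- if $k$ is even, $A_1$ is constant modulo $p^{k/2}$, and $A_2u$ is constant modulo $p^{k/2+1}$.

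So the relative change in $uw$, respectively $u/w$, has valuation at least $k/2-O(1/p)$. Since $s-1<k/2-\frac14$, (4.4) gives
$$v(w_1-w_0)=s-1+O(1/p).$$
This is positive when $c$ is large.

*Step 4: conclusion.* The coordinates $w$ and $\zeta=y/x$ come from bases of homothetic lattices. So $v(\zeta_1-\zeta_0)=v(w_1-w_0)$. The norm of $\kappa$ is constant along $\mathcal E_\eta$, so $v(x_1^2)=s+O(1/p)$. Now $\theta_t\in\Lambda_O$ gives $v(\zeta_t)\ge k+\frac12-s-O(1/p)$ for $t=0,1$. Therefore
$$s-1\ge k+\tfrac12-s-O(1/p),$$
as required. This proves Theorem B. ∎

## 5. The local self-intersection

Let $L$ be the log canonical bundle of $X'$, so that $L^{-1}=\operatorname{Lie}^{\otimes2}$ by Kodaira–Spencer. Let $\|\cdot\|_0$ be the metric pulled back from the smooth model of $X(M)$. By Lemma 2.2, (D4) and the Tate curve,
$$1\le\|\partial\|_1/\|\partial\|_0\le p^{\,n_p+O(1/p)}. \tag{5.1}$$
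If $p\nmid N$, the two metrics agree.

Consider metrics $m$ on $L^{-1}$ whose duals are semipositive. Let $\mu_m$ be the curvature measure of the dual, normalized to have mass $1$. Put
$$\mathcal I(m,m')=\frac1{\log p}\int\log\frac{\|\cdot\|_m}{\|\cdot\|_{m'}}\;d(\mu_m+\mu_{m'}).$$
This is the change in self-intersection divided by $\deg L\cdot\log p$. It satisfies the cocycle relation and is unchanged by finite pullback. It is $O(1/p)$ if the two metrics differ by a factor $p^{O(1/p)}$.

**Proposition 5.1.** *For $p\mid N$, we have $\mathcal I(\|\cdot\|_1,\|\cdot\|_0)=c_p/2+O(1/p)$.*

*Proof.* A lattice norm $\nu$ on $C^2$ induces the metric $\nu\circ\iota$ on $\operatorname{Lie}$ at any sufficiently high level. We analyse it as in [PS, §1].

Modulo $p^n$, the two coordinates of $\iota$ are sections of $\operatorname{Lie}^{-1}$ on the normalized integral model, including at the cusps. Lift them locally, express them in a $\nu$-orthonormal basis, and blow up the ideal they generate. This gives a model of the metric. On its special fibre, the dual line bundle is the pullback of $\mathcal O(1)$ under the reduction of the period map.

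So the dual metric is semipositive. Its curvature is supported at the components on which this reduction is nonconstant. At those points the Hodge–Tate line is the Gauss point of $\nu$.

Write $\iota=(x,y)$ in the basis of (2.2), and let $r=(b-a)/2\ge0$. Put
$$\nu=\max(|x|,|y|),\quad \nu_+=\max(|x|,p^{-r}|y|),\quad \nu_-=\max(p^{-r}|x|,|y|).$$
Since $\alpha$ and $\iota$ are dual, $\|\theta\|_*=p^{b/2}\nu_+\nu_-$. Let $\nu_0$ be the norm of the standard lattice.

By Theorem B and (3.1), the metrics $\|\cdot\|_1$ and $\|\cdot\|_0$ agree with $p^{b/2}\nu_+\nu_-$ and $\nu_0^2$ respectively, up to $p^{O(1/p)}$. This extends from classical points by continuity. It also extends to the cuspidal discs, on which the ratios are constant by Tate uniformization.

The ratio $p^{b/2}\nu_+\nu_-/\nu^2$ equals $p^{b/2}$ at the Gauss point of $\nu$. It equals $p^{a/2}$ at the Gauss points of $\nu_\pm$. Hence
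$$\mathcal I(p^{b/2}\nu_+\nu_-,\nu^2)=(a+b)/2=c_p/2.$$
The norms $\nu$ and $\nu_0$ have the same volume. Diagonalizing them simultaneously shows that $\log(\nu/\nu_0)$ takes opposite values at their two Gauss points. So $\mathcal I(\nu^2,\nu_0^2)=0$. ∎

## 6. The reduction graph

Let $\delta_p$ be the total length of the skeleton of $X$, with lengths measured by $v$. Let $\mu$ be Zhang's admissible measure, $K$ the canonical divisor of the graph, and $r$ the resistance function. The invariants of [Z1, Z2] are
$$\varepsilon_p=\int g_\mu(x,x)\big((2g-2)\mu+\delta_K\big),\qquad \varphi_p=-\frac{\delta_p}4+\frac14\int g_\mu(x,x)\big((10g+2)\mu-\delta_K\big),$$
where $g_\mu(x,x)=\int r(x,y)\,d\mu(y)-\frac12\iint r\,d\mu\,d\mu\ge0$. All three invariants vanish if $p\nmid N$.

**Proposition 6.1.** *Up to $O(d/p)$, we have $\delta_p=t_p\,d/12$, $\varepsilon_p=\delta_p/3$ and $\varphi_p=\delta_p/6$.*

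*Proof.* Suppose first that $t_p=0$ or that $p$ is bounded. We show that the skeleton of $Y'$, without its legs to the cusps, has diameter $O(1/p)$. Its image contains the skeleton of $X$, and $X'\to X$ stretches paths by a factor at most $24$. The stable graph of $X$ has at most $3g-3$ edges, so all three invariants are then $O(d/p)$.

Call a point above the Gauss point of $X(M)$ an *ordinary vertex*.

*Step 1: where monodromy is pro-$p$.* Let $p\ge5$. The stable pointed model of $X(Mp)$ has $p+1$ Igusa components, together with one Drinfeld component for each supersingular point [EP, §2]. So the image $\Sigma$ of its graph in $X(M)$ is a union of segments $0\le v(\mathrm{Hasse})\le p/(p+1)$, one for each supersingular disc. Modulo $p$, the decomposition group is a Borel subgroup inside each segment, and is $\mathrm{SL}_2(\mathbb F_p)$ at its end.

A non-cuspidal disc disjoint from $\Sigma$ has pro-$p$ monodromy. Indeed, its monodromy modulo $p$ acts freely on an open disc, whereas an automorphism of order prime to $p$ of a disc has a fixed point.

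For $p\le3$, discs of depth at least $3$ have pro-$p$ monodromy by (D4).

*Step 2: deep paths are short.* Let $x$ be a point of the skeleton of $Y'$, not on a leg, whose image in $X(M)$ has depth $\rho_0$. Lift the straight path from that image to the Gauss point, starting at $x$.

For $\rho<\rho_0$, let $B_\rho$ be the closed disc of depth $\rho$ containing the image. Let $n(\rho)$ be the degree over $B_\rho$ of the component containing $x$. Since $x$ lies in no open disc, $n(\rho)>1$.

Restrict to the range where the monodromy is pro-$p$. By (D3), $n(\rho)$ is the local degree along the lifted path. By (D2), the monodromy of $B_{\rho+3}$ lies in the Frattini subgroup of that of $B_\rho$. A Frattini subgroup is never transitive on a nontrivial orbit, so $n(\rho)\ge p\,n(\rho+3)$. This part of the lifted path therefore has length
$$\int\frac{d\rho}{n(\rho)}\le3\sum_{i\ge1}p^{-i}=\frac3{p-1}.$$

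*Step 3: $p\ge5$.* We claim that each lift of a segment of $\Sigma$ has length $O(1/p)$. This is trivial for bounded $p$, so let $p\ge7$ and $t_p=0$.

At a depth $\rho$ strictly between $1/(p+1)$ and $p/(p+1)$, the quotient by the canonical subgroup lies on $\Sigma$ at depth $1-\rho$ [Ka, §3.10]. So the decomposition group lies in an Iwahori subgroup $I$ and surjects onto both of its Borel quotients. The torus acts by distinct characters on the two lines of the Frattini quotient of the pro-$p$ radical. Hence the decomposition group is $I$. Since $t_p=0$, the local degree is divisible by $p$. This proves the claim.

By Serre's lemma, $\mathrm{SL}_2(\mathbb Z_p)$ fixes any point of $X(MN)$ above the end of a segment. It also permutes the ordinary vertices transitively, because the curve of prime-to-$p$ level has good reduction. So a single point of $X'$ is joined to every ordinary vertex by a lift of a segment. With Step 2, the diameter is $O(1/p)$.

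*Step 4: $p\le3$.* Fix a supersingular closed disc $B$ of depth $3$. Its monodromy is open in $\mathrm{SL}_2(\mathbb Z_p)$. Otherwise the monodromy of a smaller disc would lie in a torus or a rational Borel subgroup. By Proposition 3.1, the $C$-span of that group would contain the nonzero nilpotent $\theta$. This is impossible for a torus. For a Borel subgroup it makes the Hodge–Tate line rational, which happens only for ordinary curves [Sc, §III.3].

By (D3), the $\mathrm{SL}_2(\mathbb Z_p)$-orbit of a point of $X(MN)$ above the Gauss point of $B$ has bounded size. Every ordinary vertex is within distance $3$ of this orbit. By Step 2, the connected skeleton is covered by boundedly many sets of bounded diameter. So its diameter is $O(1)$.

*The remaining case.* Let $p$ be large and $t_p=m^{-2}$. The projection of $H$ to $\mathrm{SL}_2(\mathbb Z_p)$ normalizes $P$, so it lies in $I$. By the description of level $\Gamma_1(p)$ in [KM], the skeleton has two vertices.

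Over each supersingular $j\ne0,1728$, these vertices are joined by $d/((p+1)m)$ edges of length $1/m$. Over $j=0,1728$ there are at most as many edges, with lengths between $1/m$ and $3/m$. There are $p/12+O(1)$ supersingular values, so $\delta_p=t_p\,d/12+O(d/p)$.

The resistance between the two vertices is $O(1/(mp))$. So $\mu$ has density $(1+O(1/p))/g$ on each edge. For $x$ at position $s$ on an edge of length $l$, put $R(x)=s(l-s)/l$. Then $r(x,y)=R(x)+R(y)+O(1/p)$ for points on different edges. Hence
$$g_\mu(x,x)=R(x)+O(1/p),\qquad \int R\,d\mu=\frac{\delta_p}{6g}+O(1/p).$$
Substituting gives the formulas for $\varepsilon_p$ and $\varphi_p$. ∎

## 7. The archimedean place

We modify the hyperbolic metric to obtain a smooth conformal metric $\sigma$ on $X(\mathbb C)$.

At a cusp of width $w$, let $q_w=e^{2\pi i\tau/w}$ and $y=\operatorname{Im}\tau$. For $y\ge3$ use the Poincaré metric of the $q_w$-disc,
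$$\frac{2\pi/w}{\sinh(2\pi y/w)}\,|d\tau|.$$
On $2\le y\le3$ interpolate with $|d\tau|/y$ using a fixed cutoff. On a fixed small ball around each elliptic point, use a fixed smaller metric that is smooth on $X$.

The metric $\sigma$ has area $A\asymp d$. Its curvature and the derivatives of its curvature are uniformly bounded, and its injectivity radius is uniformly bounded below. It is pointwise at most the hyperbolic metric. Dirichlet integrals are conformally invariant, so Selberg's bound gives $\lambda_1(\sigma)\ge3/16$.

**Proposition 7.1.** *The Arakelov metric is uniformly comparable to $\sigma$, and $\mu_{\rm can}\ll dA_\sigma/g$. Faltings' invariant $\delta_\infty$ and the Kawazumi–Zhang invariant $\varphi_\infty$ are $O(g)$.*

*Proof.* The mean value inequality bounds the Bergman kernel $\mathcal K(x,y)$ of holomorphic one-forms by $O(1)$ with respect to $\sigma$. This gives the bound on $\mu_{\rm can}$.

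Write the Green function of $\sigma$ as an integral of the heat kernel. Use bounded geometry for $t\le1$ and the spectral gap for $t\ge1$. This shows that it equals $\log^+(1/\operatorname{dist})+O(1)$. Its integrals against $\mu_{\rm can}$ are then $O(1)$, so the Arakelov Green function satisfies the same estimate. Restricting to the diagonal compares the two metrics.

By [Z2, Proposition 2.5.3], $\varphi_\infty$ is an absolute constant times the integral of the Arakelov Green function against $|\mathcal K|^2$. This measure has mass $O(g)$ and bounded density, so $\varphi_\infty=O(g)$.

For $\delta_\infty$ we follow [JK] and use Soulé's formula
$$\delta_\infty=-6\log\big(\det{}'\Delta_{\rm Ar}/\operatorname{area}_{\rm Ar}\big)+O(g).$$
The conformal factor is bounded, and both curvature forms have total variation $O(g)$. So by Polyakov's formula we may replace the Arakelov metric by $\sigma$, at a cost of $O(g)$.

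The heat trace of $\sigma$ is $A/(4\pi t)+\chi(X)/6+O(At)$ for $t\le1$. It is $1+O(Ae^{-3t/16})$ for $t\ge1$. Hence $\log\det'\Delta_\sigma=O(g)$. ∎

## 8. Proof of Theorem A

Let $S=\sum m_xx$, where $m_x=1$ at cusps and $m_x=1-1/e$ at elliptic points of order $e$. The $\mathbb Q$-line bundle $L=\omega_X(S)$ has degree $d/6$ and pulls back to the bundle of §5.

The discriminant $dj^6/(j^4(j-1728)^3)$ identifies $L^6$ with $j^*\mathcal O(1)$. Give this section the norm $1/\max(1,|j|)$ at every place. The resulting adelic bundle $\bar L_0$ has $\bar L_0^2=0$, and it induces $\|\cdot\|_0$ at finite places.

Let $\bar L_1$ be obtained by using instead, at each finite place, the metric $\|\cdot\|_1$ descended from $X'$. We have $\sum_{p\mid N}(\log p)/p=O(\log\log N)$. So Proposition 5.1 gives
$$\bar L_1^2=\frac d{12}\sum_{p\mid N}c_p\log p+O(d\log\log N). \tag{8.1}$$

**Proposition 8.1.** $\omega^2=\bar L_1^2+O(d)$.

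*Proof.* Let $\bar\omega$ carry the stable metrics of $X$ and the Arakelov metric. Let $G_v=\log(\|\cdot\|_{\bar\omega}/\|\cdot\|_{\bar L_1})$, computed on cotangent vectors. These are Green functions for $S$, so
$$\bar L_1^2-\omega^2=h_{\bar L_1}(S)+h_{\bar\omega}(S)+\sum_v\int G_v\,\big(c_1(\bar L_1)+c_1(\bar\omega)\big). \tag{8.2}$$
By (5.1) and Lemma 2.1, $h_{\bar L_1}(S)=O(d)$.

*The infinite place.* On each of the $d$ translates of the standard fundamental domain, write $\sigma=\psi|d\tau|$ with $\psi\le1/y$. By Proposition 7.1, $G_\infty=-\log\psi+O(1)$ and $c_1(\bar\omega)\ll\psi^2\,dx\,dy$. So each translate contributes $O(1)$ to $\int G_\infty c_1(\bar\omega)$. The measure $c_1(\bar L_1)$ is supported on $|j|=1$, where $G_\infty=O(1)$. The total contribution is $O(d)$.

*Finite places.* By Lemma 2.2, $G_p\ge0$. Take an open disc that avoids $S$ and has depth $r$ in a maximal disc of $X$. Applying (D1) and (D2) to the solvable cover $X'\to X$ shows that on this disc
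$$G_p\le r\log p+C_p, \tag{8.3}$$
where $C_p=0$ for $p\ge5$ and $C_p=O(1)$ otherwise. By continuity, $G_p\le C_p$ on the skeleton of $X$. So $\sum_p\int G_p\,c_1(\bar\omega)=O(d)$.

For $x\in S$, take the local parameter $z_x=q_w$ at a cusp and $z_x=j-j(x)$ at an elliptic point. There are disjoint open discs $B_x$ on which $z_x$ is a coordinate of radius $p^{-s_p}$, and whose preimages in $X'$ are unions of discs containing at most one cusp each. We can take $s_p=0$ if $x$ is a cusp or $p\nmid6N$. Otherwise (D4) allows $s_p=O(n_p+1)$.

Let $r_p(x)\ge0$ be the depth of $B_x$ in its maximal disc of $X$. At infinity $\|dz_x\|\asymp1$, by Proposition 7.1. Faltings' positivity theorem [F, Theorem 5] now gives
$$0\le h_{\bar\omega}(x)=O(1)+\sum_p\big(s_p-r_p(x)\big)\log p. \tag{8.4}$$
So both $h_{\bar\omega}(x)$ and $\sum_pr_p(x)\log p$ are $O(\log N)$. In particular $h_{\bar\omega}(S)=O(d)$.

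Let $G_p^*$ be the continuous function that equals $G_p$ outside the discs $B_x$ and is constant on each of them. These discs carry no mass of $c_1(\bar L_1)$. We have $c_1(\bar L_1)=c_1(\bar\omega)+\delta_S+dd^cG_p$. Also $\int G_p^*\,dd^cG_p\le0$, because it is minus the Dirichlet energy of $G_p^*$. By (8.3),
$$0\le\int G_p\,c_1(\bar L_1)\le\int G_p\,c_1(\bar\omega)+\sum_{x\in S}\big(r_p(x)\log p+C_p\big).$$
Summing over $p$ gives $O(d)+O(d^{49/50}\log N)=O(d)$. So every term of (8.2) is $O(d)$. ∎

We have $c_p=O(n_p)$. By Lemma 2.1 we may therefore replace $d/12$ by $g$ in (8.1). This proves the formula for $\omega^2$.

Noether's formula [MB] and Zhang's formulas [Z1, Theorem 5.5; Z2, Theorem 1.3.1] state that
$$12h_F=\omega^2+\sum_p\delta_p\log p+\delta_\infty+O(g),\qquad \omega_a^2=\omega^2-\sum_p\varepsilon_p\log p,$$
$$h_{GS}=\frac{2g+1}{2g-2}\,\omega_a^2-\sum_p\varphi_p\log p-\varphi_\infty.$$
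Propositions 6.1 and 7.1 now give the other three formulas. ∎

## 9. Proofs of the corollaries

**The table.** Let $e,h,f$ be the standard basis of $\mathfrak{sl}_2$, let $\mathfrak t$ be the Lie algebra of the Cartan subgroup, and let $n=n_p$. For $p\ge5$ we find:

| Level structure | $\Lambda$ | $\{a_1,a_2,a_3\}$ |
|---|---|---|
| $\Gamma_0$ | $\langle e,ph,p^nf\rangle$ | $\{2,n,n\}$ |
| $\Gamma_1$ | $\langle e,p^nh,p^nf\rangle$ | $\{n,n,2n\}$ |
| full | $p^n\mathfrak{sl}_2$ | $\{2n,2n,2n\}$ |
| Cartan or its normalizer | $p\mathfrak t+p^n\mathfrak{sl}_2$ | $\{2,2n,2n\}$ |

None of these is exceptional. When $n=1$, we have $t_p=1$ for $\Gamma_0$ and $t_p=O(p^{-2})$ for $\Gamma_1$. In all other cases $t_p=0$. For $p\le3$ the same values hold up to $O(1)$. This gives the table of §1.

**General bounds.** We claim that, up to $O(1)$ when $p\le3$,
$$2n\le c_p-t_p/2\le c_p\le4n. \tag{9.1}$$
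Since $p^n\mathfrak{sl}_2\subset\Lambda$, we have $a_3\le2n$. At exceptional primes $a_2<a_3$. This gives the upper bound.

Let $m_1\le m_2\le n$ be the valuations of the elementary divisors of $\Lambda$ in $\mathfrak{sl}_2(\mathbb Z_p)$. Then $\sum a_i=2(m_1+m_2+n)$. The trace form is nonzero on every plane modulo $p$, so $a_1\le2m_2$. Hence $c_p\ge2n$. If $t_p\ne0$, then $n=1$ and $c_p=3$. This proves (9.1).

**Corollary 1.** Theorem A and (9.1) confine the limit points to $[2,4]$. The groups $\Gamma_0(p^2)\cap\pm\Gamma(q)$, for suitable pairs of distinct primes, realize every value.

**Corollary 2.** Zhang's inequality $e(X)\ge\omega_a^2/(4g-4)$ [Z1, Theorem 5.6] and (9.1) give the lower bound.

For the upper bound, admissible adjunction and $g_\mu(x,x)\ge0$ give
$$\hat h(x)=\frac g{g-1}\,h_{\omega_a}(x)-\frac{\omega_a^2}{(2g-2)^2}\le\frac g{g-1}\,h_{\bar\omega}(x).$$
Take $x$ with $j(x)$ a root of unity; there are infinitely many such points. Then $h_{\bar L_0}(x)=0$, $G_\infty(x)=O(1)$ and $G_p(x)\ge0$. So (5.1) gives $h_{\bar\omega}(x)\le\log N+O(\log\log N)$.

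For $X(N)$ and the Cartan curves, $\omega_a^2/g=4\log N+O(\log\log N)$. So Zhang's lower bound meets our upper bound. The curve $X_0(n^2)$ is isomorphic to the split Cartan curve of level $n$, which gives the last assertion.

By (8.4), cusps have $\hat h=O(1)$. So using a cusp as base point, as in [BC], changes $e(X)$ by only $O(\sqrt{\log N})$.

**Corollary 3.** Theorem A and (9.1) give $h_{GS}\ge2g\log N-O(g\log\log N)$. This is positive for large $N$, and there are only finitely many $\Gamma$ of bounded level. A torsion cycle has height $0$. By [Z2, Theorem 1.5.5], the Ceresa cycle is torsion exactly when the Gross–Schoen cycle is. ∎
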